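# On Universality of Bulk Local Regime of the Kicked Ising Chain

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification.* Primary 81Q50; Secondary 60B20, 11T23

**Abstract.** We study the $2^L$ quasi-energies of the kicked Ising chain of $L$ spins $1/2$ with nearest-neighbour interaction. The model contains no randomness. For every $L\ge3$ we specify at least $c\,2^L/(L\log L)$ self-dual chains with fields in $\{0,\pi/4\}$, and displace their fields and couplings by an arbitrary vector $\delta$. We prove that if $2^L|\delta|^2$ tends to infinity no faster than $L^{1/200}$, then the local statistics of the quasi-energies converge to those of the Gaussian Orthogonal Ensemble. In particular, the level spacings follow the Gaudin–Mehta law. It suffices to change one field at one site.

## 1. Introduction.

Wigner and Dyson introduced the universality conjecture to describe the spectra of individual interacting quantum systems. For random matrices it is now known in great generality. Shcherbyna [1] proved it for the deformed Laguerre ensemble, assuming only weak convergence of the spectrum of the deformation. Matrices with independent entries are treated in [2, 3], and Gaussian perturbations of a fixed matrix in [4]. Recent work reaches random regular graphs of fixed degree [5, 6]. All these proofs use an ensemble with a large supply of randomness. Here we consider the original form of the conjecture (see also [7]), in which the system is fixed and one averages only along its spectrum.

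Let $U$ be an $N\times N$ unitary matrix with cyclically ordered eigenphases $\theta_1,\dots,\theta_N$, and let $\theta$ be uniform on $[0,2\pi)$. For a bounded interval $\Delta$ put
$$\mathcal N(\Delta)=\#\{l:\ \theta_l\in\theta+2\pi\Delta/N \pmod{2\pi}\}.$$
Let $\mathrm{Sine}_1$ be the bulk limit of the Gaussian Orthogonal Ensemble (GOE), with density one. Let $E_1(s)$ be the probability that it has no point in $[0,s]$ (see [8]). For a sequence of time-reversal invariant systems, universality means the following.

(i) For any $\Delta_1,\dots,\Delta_k$, in distribution,
$$(\mathcal N(\Delta_1),\dots,\mathcal N(\Delta_k))\to(\mathrm{Sine}_1(\Delta_1),\dots,\mathrm{Sine}_1(\Delta_k)).\tag{1.1}$$

(ii) For every $s>0$,
$$N^{-1}\#\{l:\ \theta_{l+1}-\theta_l>2\pi s/N\}\to-E_1'(s).\tag{1.2}$$

A standard many-body test case is the kicked Ising chain
$$U=\exp\Big(-\frac{i\pi}4\sum_{p=1}^LX_p\Big)\exp\Big(-i\sum_{p=1}^{L-1}J_pZ_pZ_{p+1}-i\sum_{p=1}^Lh_pZ_p\Big),\qquad N=2^L,\tag{1.3}$$
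where $X_p,Z_p$ are the Pauli matrices at site $p$. Bertini, Kos and Prosen [9] studied its periodic version at the self-dual point $J_p=\pi/4$ with Gaussian fields. They proved that $\mathbf E|\mathrm{Tr}\,U^t|^2$ tends to the random matrix value for each fixed odd $t\ge7$. Related results exist for dual-unitary circuits [10], for large local dimension [11], and for a local Hamiltonian at times proportional to $L$ [12]. Properties (1.1) and (1.2) involve times of order $2^L$, which these methods do not reach, as noted in [9].

We prove (1.1) and (1.2) for a family of deterministic chains (1.3). Let $L\ge3$, let $\mathbb F$ be the field with $N$ elements, and put $n=N-1$. For $b\in\{0,1\}^L$ let $T_b$ be the tridiagonal matrix over $\mathbb F_2$ with off-diagonal entries $1$ and diagonal
$$(b_1+1,\ b_2,\ \dots,\ b_{L-1},\ b_L+1).$$
Call $b$ *admissible* if the characteristic polynomial of $T_b$ is the minimal polynomial of $\alpha+\alpha^{-1}$ for some generator $\alpha$ of $\mathbb F^*$.

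This minimal polynomial always has degree $L$, since otherwise $\alpha^{\sqrt N+1}=1$. Every irreducible polynomial of degree $L$ over $\mathbb F_2$ is the characteristic polynomial of some $T_b$, and $b$ can be computed from it efficiently [13, 14]. So there are at least $\varphi(n)/2L\ge c\,2^L/(L\log L)$ admissible vectors, where $\varphi$ is Euler's function.

Write the parameters in (1.3) as
$$h_p=\frac\pi4b_p+\delta_{\{p\}},\qquad J_p=\frac\pi4+\delta_{\{p,p+1\}},\qquad\text{and put}\quad\kappa=\frac{2^L|\delta|^2}{4\pi^2},\tag{1.4}$$
where $|\delta|$ is the Euclidean norm of $\delta=(\delta_A)\in\mathbb R^{2L-1}\setminus\{0\}$.

**Theorem 1.** *For each $L$ take any admissible $b$ and any $\delta$ with $\kappa\le L^{1/200}$. If $\kappa\to\infty$ as $L\to\infty$, then (1.1) and (1.2) hold for the chain (1.3).*

For example, one may take $J_p=\pi/4$ and $h_p=\pi b_p/4$, and then add $2^{-L/2}\log L$ to $h_1$ alone.

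The proof identifies the chain locally with a deformed random matrix ensemble. Let $\sigma_A$ be independent variables with the semicircle law on $[-2,2]$. Let $Y$ be a real symmetric matrix whose entries on and above the diagonal are independent copies of $\sum_A\delta_A\sigma_A/|\delta|$. These entries are symmetric, have variance one, and are uniformly sub-Gaussian. Put
$$H_W=\big(r\,1_{r=r'}-\sqrt\kappa\,Y_{rr'}\big)_{|r|,|r'|\le W}.\tag{1.5}$$
Matrices of this form go back to Wigner [15]. Let $\xi$ be uniform on $[0,1)$ and independent of $Y$.

**Theorem 2.** *Let $b$ be admissible, $\kappa\le L^{1/200}$ and $W=\lceil L^{1/10}\rceil$. Fix $\Delta_1,\dots,\Delta_k$. The total variation distance between the law of $(\mathcal N(\Delta_i))_{i\le k}$ and the joint law of the numbers of eigenvalues of $H_W$ in the intervals $\Delta_i+\xi$ tends to zero. If $\kappa\to0$, both laws converge to that of the lattice $\mathbb Z-\xi$.*

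Thus $|\delta|\asymp2^{-L/2}$ is the scale at which universality sets in. Perturbations of order one and typical vectors $b$ are not covered. We also do not claim convergence of moments in (1.1).

Several ingredients come from earlier work. Ippoliti and Long [16] and Tsuji [17] used Clifford circuits of maximal period and character sum bounds to prove eigenstate thermalization. The levels of those circuits are essentially equally spaced. The emergence of random matrix statistics under small perturbations of an arithmetic system was observed numerically for cat maps [18]. The semicircle law for their diagonal matrix elements was conjectured in [19], and Katz [20] developed the theory of the corresponding sums. Our contribution is to realize this structure in (1.3), to prove joint independence of all the matrix elements, and to deduce the statistics of individual levels.

Section 2 expresses the matrix elements as character sums and computes their joint moments. Section 3 proves the theorems, with the proofs of the lemmas collected in Section 3.1. The letters $C,c$ denote positive constants that may change from line to line and do not depend on $L,b,\delta$.

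## 2. The character sum formulas.

Let $U_0$ be (1.3) at $\delta=0$, and let $Z_A=\prod_{p\in A}Z_p$. Then
$$U=U_0e^{-iV},\qquad V=\sum_A\delta_AZ_A.$$
Put $\psi(y)=(-1)^{\mathrm{tr}\,y}$, where $\mathrm{tr}:\mathbb F\to\mathbb F_2$ is the trace. On $\ell^2(\mathbb F)$ define
$$(Rf)(y)=f(\alpha y),\qquad (P_{a,a'}f)(y)=\psi(a'y)f(y+a).$$
These operators satisfy
$$P_{a,a'}P_{e,e'}=\psi(ae')P_{a+e,\,a'+e'},\qquad R^{-1}P_{a,a'}R=P_{\alpha a,\,a'/\alpha}.\tag{2.1}$$
We write $\simeq$ for equality up to a factor of modulus one.

**Proposition 1.** *If $b$ is admissible, there is a unitary identification of $(\mathbb C^2)^{\otimes L}$ with $\ell^2(\mathbb F)$ under which $U_0\simeq R$ and $Z_A\simeq P_{a_A,a_A}$. The elements $a_A$, $A\ne\emptyset$, are distinct and nonzero.*

*Proof.* Conjugation by $e^{\pm i\pi P/4}$, with $P$ a Pauli product, fixes a Pauli product $Q$ that commutes with $P$. Otherwise it sends $Q$ to a multiple of $PQ$. With $T=T_b$ and $Z_p(t)=U_0^{-t}Z_pU_0^t$, this gives
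$$Z_p(-1)\simeq X_pZ_p,\qquad Z_p(1)\simeq X_pZ_p\prod_{p'}Z_{p'}^{T_{pp'}}.$$
Hence $Z_p$ anticommutes with $Z_{p'}(1)$ exactly when $p=p'$, and
$$Z_p(2)\simeq Z_p\prod_{p'}Z_{p'}(1)^{T_{pp'}}.\tag{2.2}$$

Put $\tau=\alpha+\alpha^{-1}$. By admissibility there is a linear isomorphism $\mathbb F_2^L\to\mathbb F$ carrying $T$ to multiplication by $\tau$. Since $T$ is symmetric, the dot product becomes $\mathrm{tr}(\beta aa')$ for some $\beta\neq0$. Every element of $\mathbb F$ is a square, so we can rescale the isomorphism to get $\beta=\tau$. The images $a_p$ of the standard basis then satisfy
$$\mathrm{tr}(\tau a_pa_{p'})=1_{p=p'},\qquad \sum_{p'}T_{pp'}a_{p'}=\tau a_p.$$

By (2.1), Hermitian unitary multiples of $P_{a_p,a_p}$ and $P_{\alpha a_p,a_p/\alpha}$ obey the same commutation relations as $Z_p$ and $Z_p(1)$. These are the relations of $L$ independent pairs of Pauli matrices, whose representation of dimension $2^L$ is unique. We identify the two spaces accordingly and put $a_A=\sum_{p\in A}a_p$.

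By (2.2) and $\alpha^{\pm2}=1+\alpha^{\pm1}\tau$, conjugations by $U_0$ and by $R$ agree on these generators up to signs. Therefore $U_0\simeq P_{e,e'}R$ for some $e,e'$. A further conjugation by $P_{u,u'}$ adds $((1+\alpha^{-1})u,(1+\alpha)u')$ to $(e,e')$ and changes only the signs of the $Z_A$. Choose $u,u'$ so that the sum is zero. $\square$

The phase of $U_0$ does not affect the law of $\mathcal N$, so we take $U_0=R$. For $j\in\mathbb Z_n$ let $\chi_j$ be the character of $\mathbb F^*$ with $\chi_j(\alpha)=e^{2\pi ij/n}$, extended by $\chi_j(0)=0$. Then $R\chi_j=e^{2\pi ij/n}\chi_j$. The remaining eigenvector of $R$ is the indicator of $0$.

The antiunitary involution $(\Theta f)(y)=N^{-1/2}\sum_{y'}\psi(yy')\overline{f(y')}$ satisfies $\Theta P_{a,a}\Theta=\psi(a^2)P_{a,a}=P_{a,a}^*$. So it commutes with every $Z_A$. For $j\ne0$ we have $\Theta\chi_j\simeq\chi_j$, the factor being a normalized Gauss sum. Choose unit vectors $\phi_j\simeq n^{-1/2}\chi_j$ with $\Theta\phi_j=\phi_j$ for $j\neq0$. Then
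$$s_A(j,k)=nN^{-1/2}\langle\phi_j,Z_A\phi_k\rangle\qquad(j,k\ne0)$$
is real and symmetric. We set $s_A(j,k)=0$ if $j=0$ or $k=0$.

The substitution $y=a/(1+v)$ gives
$$\langle\chi_{j+r},P_{a,a}\chi_{j+r'}\rangle=\chi_{r'-r}(a)\sum_{v\ne0,1}\chi_j(v)\,t_\iota(v),\tag{2.3}$$
where $\iota=(c,r,r')$ with $c=a^2\in\mathbb F^*$, and
$$t_\iota(v)=\chi_{r'}(v)\,\chi_{r-r'}(1+v)\,\psi\Big(\frac c{1+v}\Big),\qquad t_\iota(1)=0.$$

**Proposition 2.** *Let $j$ be uniform in $\mathbb Z_n$, and let $\epsilon_r$ be independent uniform signs, independent of $j$. Consider the variables $\epsilon_r\epsilon_{r'}s_A(j+r,j+r')$, indexed by $A\ne\emptyset$ and by unordered pairs $\{r,r'\}$ in $\mathbb Z_n$, with $r=r'$ allowed. They are bounded by $2$. For every $k$, each of their mixed moments of degree $k$ differs by at most $C^kN^{-1/2}$ from the same moment of independent semicircular variables.*

*Proof.* Fix an order for each unordered pair. For a finite extension $E$ of $\mathbb F$, define $t_\iota$ on $E^*$ by composing the characters with the norm and the trace. For a character $\chi$ of $E^*$ put
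$$K_\iota(\chi)=-|E|^{-1/2}\sum_{v\in E^*}\chi(v)t_\iota(v),$$
and write $\langle\cdot\rangle_E$ for the average over $\chi$.

*Step 1: Katz's theory.* The function $t_\iota$ is the trace function of a rank one sheaf on $\mathbb G_m\setminus\{1\}$. This sheaf is tame at $0$ and $\infty$ and has Swan conductor $1$ at $1$. So $K_\iota$ is the Mellin transform of a geometrically irreducible perverse sheaf $\mathcal M_\iota$ on $\mathbb G_m$, pure of weight zero, with generic rank $1$ and Euler characteristic $2$. In particular $|K_\iota|\le2$, and so $|s_A|\le2$.

We use the following results of [20, Chs. 2–8 and 28].

* Under middle convolution, finitely many $\mathcal M_\iota$ generate a Tannakian category. Its unit is the punctual sheaf at $1$, and dimension is the Euler characteristic. Its geometric group $\mathbf G\subset\prod_\iota GL_2$ is reductive and is normal in the arithmetic group, which also lies in $\prod_\iota GL_2$. The dual of $\mathcal M_\iota$ has Mellin transform $\overline{K_\iota}$.
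* A geometrically irreducible object that is not isomorphic to a nontrivial multiplicative translate of itself stays irreducible under the identity component of $\mathbf G$.
* Let $\mathcal M$ be a convolution of $k$ of the $\mathcal M_\iota$ or their duals. It is pure of weight zero and has generic rank at most $k2^{k-1}$. Its Mellin transform is bounded by $2^k$. It equals the product of the $k$ Mellin transforms, except at the at most $2k$ characters that cancel the local monodromy of a factor at $0$ or $\infty$.

The average of the Mellin transform of $\mathcal M$ is the trace of Frobenius on its stalk at $1$. The punctual part of this stalk is the space $\mathcal M^{\mathbf G}$ of invariants, which is pure of weight zero. The rest has weights at most $-1$ and dimension at most the generic rank. So the corresponding product $\Pi$ of $k$ factors $K_\iota$ or $\overline{K_\iota}$ satisfies
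$$\big|\langle\Pi\rangle_E-\mathrm{Tr}(\mathrm{Frob}_E\,|\,\mathcal M^{\mathbf G})\big|\le C^k|E|^{-1/2}.\tag{2.4}$$
Frobenius acts trivially on those invariants that are fixed by all of $\prod GL_2$.

The only singularity of $\mathcal M_\iota$ in $\mathbb G_m$ is $1$, so it is not isomorphic to a nontrivial translate of itself. Hence each projection of $\mathbf G$ contains $SL_2$, and (2.4) gives
$$\langle|K_\iota|^4\rangle_E\to2\qquad(|E|\to\infty).\tag{2.5}$$

*Step 2: pairs.* We claim that
$$\langle|K_\iota|^2|K_{\iota'}|^2\rangle_E\to1\qquad(\iota\ne\iota').\tag{2.6}$$
Put $\rho_{\iota\iota'}(u)=\sum_vt_\iota(uv)\overline{t_{\iota'}(v)}$. By Parseval's identity, the left side of (2.6) equals both
$$|E|^{-2}\sum_u|\rho_{\iota\iota'}(u)|^2\qquad\text{and}\qquad|E|^{-2}\sum_u\rho_{\iota\iota}(u)\overline{\rho_{\iota'\iota'}(u)}.\tag{2.7}$$

First let $\iota=(c,r,r')$ and $\iota'=(c',r,r')$, where $c=c'$ is allowed. Then $\rho_{\iota\iota'}(1)=|E|\,1_{c=c'}+O(1)$. For $u\ne1$, the substitution $w=(1+uv)/(1+v)$ gives
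$$\rho_{\iota\iota'}(u)=\psi\Big(\frac{c+c'u}{1+u}\Big)\sum_{w\ne0,1,u}\chi_r(w)\chi_{r'}(u/w)\,\psi\Big(\frac{c'w+cu/w}{1+u}\Big).\tag{2.8}$$
Rescale $w$ by $\sqrt{c/c'}$ and put $\gamma=\sqrt{cc'}$. Up to a factor of modulus one and an error $O(1)$, (2.8) becomes
$$\mathcal K_{\gamma,r,r'}(u)=(\chi_r\chi_{r'})\Big(\frac{1+u}\gamma\Big)\sum_{yy'=\gamma^2u/(1+u)^2}\chi_r(y)\chi_{r'}(y')\psi(y+y').$$
When $c=c'$, the factor is the constant $\psi(c)$.

The last sum is a twisted Kloosterman sum. By [21, Chs. 4 and 7], $-\mathcal K_{\gamma,r,r'}$ is the trace function of a lisse sheaf of rank two on $\mathbb G_m\setminus\{1\}$, pure of weight one. Its local monodromy at $0$ has the characters $\chi_r,\chi_{r'}$.

Apply the first formula in (2.7) with $c=c'=\gamma$ and use (2.5). For every $\gamma\in\mathbb F^*$ we get
$$|E|^{-2}\sum_{u\ne0,1}|\mathcal K_{\gamma,r,r'}(u)|^2\to1.\tag{2.9}$$
The same formula with $c\ne c'$ now proves (2.6) when the pairs $\{r,r'\}$ coincide.

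By Deligne's theorem [22], (2.9) also shows that the rank two sheaves are geometrically irreducible. For different pairs $\{r,r'\}$ they are not geometrically isomorphic, because their monodromies at $0$ differ. By the same theorem, the correlation sum of their trace functions is $O(|E|^{3/2})$. Only the term $u=1$ then survives in the second formula of (2.7). This proves (2.6).

*Step 3: the group.* The image of $\mathbf G$ in $\prod PGL_2$ maps onto each factor. Suppose it does not map onto some pair of factors. By Goursat's lemma the two adjoint representations are then isomorphic, so the space of invariants belonging to $|K_\iota|^2|K_{\iota'}|^2$ has dimension two. The Frobenius eigenvalues on it have modulus one. The trace in (2.4) therefore tends to $2$ along suitable extensions, contradicting (2.6).

A subgroup of a finite product of nonabelian simple groups that maps onto every pair of factors is the whole product. Taking commutators, we obtain $\mathbf G\supset\prod SL_2$.

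*Step 4: moments.* View a monomial in the variables of the proposition as a multigraph with edges $\{r,r'\}$. If some vertex has odd degree, both moments vanish. Otherwise orient the edges so that each vertex has equal in-degree and out-degree. The signs and the phases of the $\phi_j$ then cancel. By (2.3), for all but $2k$ values of $j$, the monomial is a constant of modulus one times a product of factors $K_\iota(\chi_j)$ and $\overline{K_\iota(\chi_j)}$.

If some variable occurs an odd number of times, the element $-1$ of its copy of $SL_2$ acts by $-1$, so there are no invariants. Otherwise the monomial is $\prod_\iota|K_\iota|^{2k_\iota}$. Its invariants are then fixed by $\prod GL_2$. Their dimension is the product of the Catalan numbers of orders $k_\iota$, which is the semicircular moment. In both cases (2.4) with $E=\mathbb F$ finishes the proof. $\square$

## 3. Proof of Theorems 1 and 2.

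We begin with Theorem 2. Let $V'$ be $V$ compressed to the span of $\{\phi_j:j\ne0\}$ and extended by zero. Put
$$U'=R\,(1-iV'/2)(1+iV'/2)^{-1}.$$
We have $\|V\|\le C(L\kappa/N)^{1/2}$, and $V-V'$ has rank at most four. Hence, in trace norm,
$$\|U-U'\|_1\le C\|V\|+CN\|V\|^3\to0.$$

Write $U'=Ue^{iB}$ with $B$ Hermitian and $\|B\|_1\le\frac\pi2\|U-U'\|_1$. Along the path $Ue^{isB}$, the velocities of the eigenphases are diagonal entries of $B$ in an orthonormal basis. So the eigenphases travel a total distance $o(1)$. A count $\mathcal N(\Delta_i)$ can change only if an endpoint of its arc is swept, which has probability $o(1)$. We may therefore replace $U$ by $U'$. With a further error $O(1/N)$ in probability, we discard the eigenvector supported at $0$ and measure phases in units of $2\pi/n$.

Write $\theta=2\pi(j+\xi)/n$, with $j\in\mathbb Z_n$ and $\xi\in[0,1)$ uniform and independent. In the basis $\epsilon_r\phi_{j+r}$, $|r|\le(n-1)/2$, the matrix of $nV'/2\pi$ is
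$$\mathcal V=\sqrt\kappa\,S,\qquad S_{rr'}=\epsilon_r\epsilon_{r'}\sum_A\frac{\delta_A}{|\delta|}\,s_A(j+r,j+r').\tag{3.1}$$
Since $\sum|\delta_A|\le\sqrt{2L}\,|\delta|$, Proposition 2 gives, for any entries $e_1,\dots,e_k$,
$$|\mathbf E\,S_{e_1}\cdots S_{e_k}-\mathbf E\,Y_{e_1}\cdots Y_{e_k}|\le(C\sqrt L)^kN^{-1/2}.\tag{3.2}$$

Call $x$ a *level* if $e^{2\pi i(j+x)/n}$ is an eigenvalue of $U'$. Let $\mathrm{neg}$ denote the number of negative eigenvalues of a matrix. For $x\notin\frac12\mathbb Z$ put
$$D(x)=\mathrm{diag}\Big(\frac n\pi\tan\frac{\pi(r-x)}n\Big),\qquad\nu(x)=\mathrm{neg}(D(x)-\mathcal V)-\mathrm{neg}\,D(x).\tag{3.3}$$

**Lemma 1.** *Let $x<y<x+n$, where $x,y\notin\frac12\mathbb Z$ are not levels. The number of levels in $(x,y)$, with multiplicity, is $\#(\mathbb Z\cap(x,y))+\nu(y)-\nu(x)$.*

The norm of $\mathcal V$ can be exponentially large. Nevertheless $\nu$ is determined by a small block of $\mathcal V$. We need this in two settings, both with indices $|r|\le W'$.

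(a) $W'=(n-1)/2$, $W=\lceil L^{1/10}\rceil$, and $\mathcal V,D$ are given by (3.1) and (3.3).

(b) $W\le W'\le2W$, $\mathcal V=\sqrt\kappa\,Y$, and $D(x)=\mathrm{diag}(r-x)$.

In both settings define $\nu$ by the second formula in (3.3). Let $H$ be the block $|r|,|r'|\le W$ of $\mathrm{diag}(r)-\mathcal V$, and put
$$\nu_0(x)=\mathrm{neg}(H-x)-\#\{r:\ -W\le r<x\}.$$

**Lemma 2.** *Fix $x_0$ and let $x=x_0+\xi$. If $\kappa\le W^{1/20}$, then in either setting, with probability at least $1-CW^{-1/50}$,*
$$\mathrm{dist}(x,\mathrm{spec}\,H)\ge W^{-1/4}\qquad\text{and}\qquad\nu(x)=\nu_0(x).$$

**Lemma 3.** *For $W=\lceil L^{1/10}\rceil$, the blocks $|r|,|r'|\le W$ of $S$ and $Y$ can be coupled so that they differ in norm by at most $L^{-1/20}$ with probability $1-o(1)$.*

Apply Lemmas 1 and 2 at the endpoints of the intervals $\Delta_i+\xi$. With probability $1-o(1)$, the number of levels in each interval equals the number of eigenvalues of $H$ in it. By Lemma 3, with probability $1-o(1)$,
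$$\|H-H_W\|\le\sqrt\kappa\,L^{-1/20}=o(W^{-1/4}).$$
The endpoints are at distance at least $W^{-1/4}$ from the spectrum of $H$, so $H$ and $H_W$ give the same counts. This proves the first assertion of Theorem 2.

Next take an integer $W_0$ with $\kappa^{20}\le W_0\le W$. Apply Lemma 2(b) along $W_0,2W_0,4W_0,\dots,W$ and sum the errors. We obtain
$$\mathbf P\{H_W\text{ and }H_{W_0}\text{ have different counts in some }\Delta_i+\xi\}\le CW_0^{-1/50}.\tag{3.4}$$
If $\kappa\to0$, then $H_{W_0}\to\mathrm{diag}(r)$ in probability for each fixed $W_0$. Letting $W_0\to\infty$ completes the proof of Theorem 2.

If $\kappa\to\infty$, we take $W_0=\lceil\kappa^{20}\rceil$ and need universality for $H_{W_0}$. We follow the usual route of a local law, a Gaussian component and a four moment comparison [2, 3, 4]. A closely related local law appears in [23]. Below, *with overwhelming probability* means that the failure probability decays faster than every power of the matrix size.

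**Lemma 4.** *Let $s\to\infty$ and $M=2W+1\asymp s^{20}$. Let $\widetilde Y$ be real symmetric with independent, centred, uniformly sub-Gaussian entries, of variance one off the diagonal. Put*
$$G(z)=\big(\mathrm{diag}(r)_{|r|\le W}-\sqrt s\,\widetilde Y-z\big)^{-1},\qquad\mu(z)=\int_{-M/2}^{M/2}\frac{du}{u-z}.$$
*Fix $\varepsilon\in(0,1)$. With overwhelming probability, uniformly for $|\Re z|\le M/4$ and $s^\varepsilon\le\Im z\le10M$,*
$$\mathrm{Tr}\,G(z)=\mu(z)+o(1),\qquad|G_{rr'}(z)|^2\le\frac C{(s+|r-\Re z|)(s+|r'-\Re z|)}.$$

**Lemma 5.** *If $\kappa\to\infty$ and $W_0=\lceil\kappa^{20}\rceil$, the eigenvalue point process of $H_{W_0}$ converges in distribution to $\mathrm{Sine}_1$.*

Since $\mathrm{Sine}_1$ is translation invariant, Theorem 2, (3.4) and Lemma 5 give (1.1). For (1.2), put $s_l=N(\theta_{l+1}-\theta_l)/2\pi$. By (1.1),
$$N^{-1}\sum_l(s_l-s)_+=\mathbf P\{\mathcal N([0,s])=0\}\to E_1(s).$$
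The functions on the left are convex and $E_1$ is differentiable, so their right derivatives converge to $E_1'$. This is (1.2), and Theorem 1 follows.

### 3.1. Proofs of the lemmas

**Proof of Lemma 1.** Let $\Omega=\mathrm{diag}(e^{2\pi i(r-x)/n})$. Writing an eigenvector as $(1+i\pi\mathcal V/n)u$, we turn the eigenvalue equation into
$$(\Omega-1)u=\frac{i\pi}n(\Omega+1)\mathcal Vu.\tag{3.5}$$
Away from the poles of $D$, this says $(D(x)-\mathcal V)u=0$. Between poles $D'(x)$ is negative definite. So $\mathrm{neg}(D-\mathcal V)$ increases at each level by its multiplicity, and $\mathrm{neg}\,D$ increases by one at each integer.

Neither side of the claimed identity changes under a small Hermitian perturbation of $\mathcal V$. We may thus assume that no pole is a level. At a pole, one diagonal entry of $D$ jumps from $-\infty$ to $+\infty$. By (3.5), the block of $D-\mathcal V$ on the other coordinates is invertible there. The same holds for $D$, since $n$ is odd and so the poles are not integers. By the Schur complement formula both negative indices drop by one, and $\nu$ does not change. $\square$

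**Proof of Lemma 2.** We may assume that $W$ is large. Use the subscript $0$ for the indices $|r|\le W$ and $1$ for the others. Put $\Lambda=W^{1/8}$ and $w=\mathrm{diag}(|r-i\Lambda|^{-1})$. Then
$$\sum_{|r|\le W}w_r\le C\log W,\qquad\sum_{|r|\le W'}w_r\le CW^{10},\qquad\sum_rw_r^2\le C/\Lambda.$$

*The inner block.* Let $B=w^{1/2}\mathcal V_{00}w^{1/2}$. The moment $\mathbf E\,Y_{r_1r_2}Y_{r_2r_3}Y_{r_3r_4}Y_{r_4r_1}$ vanishes unless $r_1=r_3$ or $r_2=r_4$. Using (3.2) in setting (a), we get
$$\mathbf E\,\mathrm{Tr}\,B^4\le C\kappa^2\Lambda^{-1}\log^2W\le CW^{-1/50}.$$
So we may assume $\|B\|\le1/2$. The matrix $w^{1/2}(H-i\Lambda)w^{1/2}+B$ is unitary. Hence $G_0=(H-i\Lambda)^{-1}$ satisfies
$$\|w^{-1/2}G_0w^{-1/2}\|\le2,\qquad\|w^{-1/2}G_0\|,\ \|G_0w^{-1/2}\|\le2\Lambda^{-1/2},\qquad\|G_0\|_{HS}^2\le C\Lambda^{-1}\log W.$$

By the last bound, $H$ has at most $C\Lambda\log W$ eigenvalues in $[-\Lambda,\Lambda]$. As $\xi$ is uniform and independent of $H$, we have $\mathrm{dist}(x,\mathrm{spec}\,H)\ge W^{-1/4}$ outside an event of probability $CW^{-1/8}\log W$. The identity
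$$(H-x)^{-1}=G_0+(x-i\Lambda)G_0^2+(x-i\Lambda)^2G_0(H-x)^{-1}G_0$$
then gives
$$\|w^{-1/2}(H-x)^{-1}w^{-1/2}\|\le C\Lambda W^{1/4}=CW^{3/8}.\tag{3.6}$$

*The outer block.* Let $g$ be diagonal, with $g_r=1/D_r(x)$ for $|r|>W$ and $g_r=0$ otherwise. Then $|g_r|\le C_0w_r$ and $|g_r+g_{-r}|\le C/r^2$. Consequently
$$\Big|\sum_rg_r^m\Big|\le C_mW^{-m/2}\qquad(m\ge1).\tag{3.7}$$
Put $\Gamma_\ell=\mathcal V(g\mathcal V)^\ell$. We claim that for $\ell\le60$ and any nonrandom diagonal $v\ge0$,
$$\mathbf E\|v^{1/2}\Gamma_\ell v^{1/2}\|_{HS}^2\le C\kappa^{\ell+1}W^{-\ell}(\mathrm{Tr}\,v)^2.\tag{3.8}$$

To see this, condition on $\xi$ and expand the square. There are two indices weighted by $v$ and $2\ell$ indices weighted by $g$. For $Y$, the expectation of the $2\ell+2$ matrix entries is bounded and depends only on which indices coincide. By inclusion–exclusion it is a linear combination, with bounded coefficients, of the indicators that the indices are constant on the classes of a partition.

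For each partition the sum factorizes over the classes. A class with $m$ indices of weight $g$ and none of weight $v$ is bounded by (3.7). If it also contains $e\ge1$ indices of weight $v$, it is bounded by $(C/W)^m(\mathrm{Tr}\,v)^e$. This proves (3.8) in setting (b). In setting (a) we have $\sum|g_r|\le CL$, so (3.2) adds at most $\kappa^{\ell+1}(\mathrm{Tr}\,v)^2L^CN^{-1/2}$, which is negligible.

Let $\beta_{\ell+1}=C_0\|w^{1/2}\Gamma_\ell w^{1/2}\|$. Since $\Gamma_{\ell+\ell'+1}=\Gamma_\ell\,g\,\Gamma_{\ell'}$, we have $\beta_{m+m'}\le\beta_m\beta_{m'}$. For $31\le m\le61$, (3.8) with $v=w$ gives $\mathbf E\beta_m^2\le CW^{-8}$. So with probability at least $1-CW^{-4}$, all these $\beta_m$ are at most $W^{-2}$. On this event
$$\beta_m\le W^{-2\lfloor m/31\rfloor}\qquad(m\ge31).\tag{3.9}$$

In particular $g\mathcal V$ has spectral radius less than one. Therefore $(D-s\mathcal V)_{11}$ is invertible for $0\le s\le1$, and $\mathrm{neg}(D-\mathcal V)_{11}=\mathrm{neg}\,D_{11}$. The Schur complement of $(D-\mathcal V)_{11}$ is $H-x-\Sigma$, where
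$$\Sigma=\sum_{\ell\ge1}(\Gamma_\ell)_{00}+\big(\mathrm{diag}(r-x)-D(x)\big)_{00}.$$

The last term is $O(W^3/n^2)$ in setting (a) and zero in (b). For $\ell\ge30$ use (3.9). For $1\le\ell<30$ use (3.8) with $v_r=w_r1_{|r|\le W}$; its right side is at most $CW^{-9/10}\log^2W$. Thus, outside an event of probability $CW^{-1/10}\log^2W$,
$$\|w^{1/2}\Sigma w^{1/2}\|\le CW^{-2/5}.$$
Since $3/8<2/5$, (3.6) shows that $H-x-s\Sigma$ is invertible for $0\le s\le1$. So the Schur complement has the same negative index as $H-x$. Additivity of inertia gives $\nu(x)=\nu_0(x)$. $\square$

**Proof of Lemma 3.** Regard the two blocks as vectors $S,Y\in\mathbb R^d$, where $d\le CL^{1/5}$. Their coordinates are bounded by $3\sqrt L$. Expanding the exponential and using (3.2), we get
$$|\mathbf Ee^{iu\cdot S}-\mathbf Ee^{iu\cdot Y}|\le N^{-1/2}\exp(C\sqrt L\,\|u\|_1).$$
This is at most $N^{-1/4}$ when $\|u\|_\infty\le T:=c\sqrt L/d$, with $c$ small.

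Let $\zeta\in\mathbb R^d$ be independent of the blocks, with independent coordinates of density proportional to $y^{-4}\sin^4(y/4)$. Its characteristic function is supported in $[-1,1]^d$, and
$$\mathbf E\|\zeta/T\|_1\le Cd/T\le CL^{-1/10}.$$
By Fourier inversion, the densities of $S+\zeta/T$ and $Y+\zeta/T$ differ by at most $T^dN^{-1/4}$. Both vectors lie in $[-4\sqrt L,4\sqrt L]^d$ with probability $1-o(1)$. Their total variation distance is thus at most $(8L)^dN^{-1/4}+o(1)=o(1)$. Couple the two smoothed vectors so that they coincide with probability $1-o(1)$, and apply Markov's inequality to the two copies of $\zeta/T$. $\square$

**Proof of Lemma 4.** Write $\eta=\Im z$ and $m=\mathrm{Tr}\,G$. On the stated domain, $|\mu|\le C$ and $\Im\mu\ge c_0>0$. Let $G'$ be the resolvent with two indices $r\neq r'$ removed. Then $|\mathrm{Tr}\,G'-m|\le C/\eta$ and $\|G'\|_{HS}^2=\eta^{-1}\Im\mathrm{Tr}\,G'$. The Schur complement formula and the Hanson–Wright inequality give, with overwhelming probability,
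$$\begin{pmatrix}G_{rr}&G_{rr'}\\G_{r'r}&G_{r'r'}\end{pmatrix}^{-1}=\begin{pmatrix}r-z-sm&0\\0&r'-z-sm\end{pmatrix}+O(\varrho),\tag{3.10}$$
where
$$\varrho=(\log s)^3\Big(\sqrt s+s\sqrt{(1+\Im m)/\eta}\Big).$$
A union bound over a net of polynomial size makes (3.10) simultaneous in $r,r',z$.

Suppose $|m-\mu|\le c_0/2$ at a point $z$. Then $\varrho=o(s)$ and $|r-z-sm|\ge c(s+|r-\Re z|)$. Inverting (3.10) gives the bound on $G_{rr'}$. Summing the diagonal entries gives
$$m=\sum_r\frac1{r-z-sm}+O(\varrho/s)=\mu(z+sm)+o(1)=\mu(z)+o(1),$$
because $|\mu'|\le C/M$ between $z$ and $z+sm$.

The supposition holds at $\eta=10M$, since $\|\widetilde Y\|\le C\sqrt M$ with overwhelming probability. By continuity in $\eta$ it holds on the whole domain. $\square$

**Proof of Lemma 5.** Put $M=2W_0+1$. We use the following case of [4, Theorem 2.2].

*Let $Q$ be a real symmetric $M\times M$ matrix with $\|Q\|\le M^C$, and let $m_Q(z)=M^{-1}\mathrm{Tr}(Q-z)^{-1}$. Suppose $c\le\Im m_Q(z)\le C$ for $|\Re z|\le a$ and $\eta_*\le\Im z\le10$. Suppose also that, for a fixed $\sigma>0$,*
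$$\eta_*\ge M^{\sigma-1},\qquad a\le M^{-\sigma},\qquad M^\sigma\eta_*\le t\le M^{-\sigma}a^2.$$
*Let $\mathcal G$ be a GOE matrix with off-diagonal variance one. Let $\rho_t$ be the density of the free convolution of the spectral measure of $Q$ with the semicircle law of variance $t$. Multiply the eigenvalues of $Q+\sqrt{t/M}\,\mathcal G$ by $M\rho_t(0)$. Then their correlation functions converge vaguely to those of $\mathrm{Sine}_1$.*

The moments of $\mathrm{Sine}_1$ determine its law, so the point processes also converge in distribution.

*Step 1: a model with a Gaussian component.* The entries of $Y$ have fourth cumulant $k_4=-\sum\delta_A^4/|\delta|^4\in[-1,0)$. Let $y$ be a symmetric three-valued variable with variance one and fourth moment $3+16k_4/9\in[11/9,3]$. Let $y'$ be an independent standard Gaussian. Then $(\sqrt3\,y+y')/2$ has the same first four moments as an entry of $Y$.

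Let $H'$ be the matrix (1.5) of size $M$ with these entries. We can write
$$H'/M=Q+\sqrt{t/M}\,\mathcal G,\qquad t=\kappa/8M,$$
where $Q$ is independent of $\mathcal G$ and $MQ$ has the form in Lemma 4 with $s=7\kappa/8$. That lemma gives $m_Q(z)=\mu(Mz)+o(1)$. It therefore verifies the hypotheses above with $\eta_*=\sqrt\kappa/M$ and $a=M^{-1/10}$, with overwhelming probability.

It remains to find the density. Let $m_t$ be the Stieltjes transform of $\rho_t$, and let $\omega=tm_t(i0)$. The equation $m_t(z)=m_Q(z+tm_t(z))$ implies
$$tM^{-1}\mathrm{Tr}\,|Q-\omega|^{-2}\le1,\qquad|\omega|\le\sqrt t.$$
If $\Im\omega\le\eta_*$, the left side of the first inequality would be at least $ct/\eta_*>1$. So $\Im\omega>\eta_*$, and
$$\pi\rho_t(0)=\Im m_Q(\omega)=\Im\mu(M\omega)+o(1)=\pi+o(1).$$
Hence the eigenvalues of $H'$ converge to $\mathrm{Sine}_1$.

*Step 2: comparison.* Fix a nonnegative $f\in C_c^\infty(\mathbb R)$, and put $\Phi(H)=e^{-\mathrm{Tr}f(H)}$. It suffices to show that $\mathbf E\Phi(H_{W_0})-\mathbf E\Phi(H')\to0$. We replace the entries one at a time. Take $\varepsilon=1/100$ and $v_r=(\kappa+|r|)^{-1}$.

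Consider the step at the entry $(r,r')$, and let $k,l\in\{r,r'\}$. Lemma 4 applies to the current matrix. With overwhelming probability it gives $|G_{kl}|\le C(v_kv_l)^{1/2}$ for $\Im z=\kappa^\varepsilon$ and bounded $\Re z$. Since $\kappa^{1/2+\varepsilon}(v_rv_{r'})^{1/2}\to0$, the resolvent identity preserves this bound when $Y_{rr'}$ is set to any value in $[-\kappa^\varepsilon,\kappa^\varepsilon]$.

The function $\eta\,\Im G_{kk}$ increases with $\eta=\Im z$, and $|(G^2)_{kl}|\le\eta^{-1}(\Im G_{kk}\,\Im G_{ll})^{1/2}$. Integrating in $\eta$, we obtain for $0<\eta\le1$
$$|G_{kl}|+\eta\,|(G^2)_{kl}|\le C\kappa^\varepsilon\eta^{-1}(v_kv_l)^{1/2}.$$
For $1\le q\le5$, the $q$-th derivative of $\mathrm{Tr}\,G$ in $Y_{rr'}$ is therefore at most
$$C\eta^{-q-1}\big(\kappa^{1/2+\varepsilon}(v_rv_{r'})^{1/2}\big)^q.$$

Apply the Helffer–Sjöstrand formula with an almost analytic extension $\tilde f$ supported in $|\Im z|\le1$ and satisfying $|\bar\partial\tilde f|\le C|\Im z|^6$. The same bound, without the power of $\eta$, follows for the derivatives of $\mathrm{Tr}f$. So the fifth derivative of $\Phi$ is at most $C\kappa^{5/2+5\varepsilon}(v_rv_{r'})^{5/2}$. On the exceptional events it is at most $C\kappa^{5/2}$, and their contribution is negligible.

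Expand $\Phi$ about $Y_{rr'}=0$. The terms of order at most four have the same expectation in the two models. Summing the remainders gives
$$|\mathbf E\Phi(H_{W_0})-\mathbf E\Phi(H')|\le C\kappa^{5/2+5\varepsilon}\Big(\sum_rv_r^{5/2}\Big)^2+o(1)\le C\kappa^{-1/2+5\varepsilon}+o(1)\to0.\qquad\square$$
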